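\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[The lattice point problem for $\SL(n,\Z)$ in large rank]{The lattice point problem for $\SL(n,\Z)$ in large rank via a bilinear circle method}
\author{Claude}
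\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $n$, the number of matrices in $\SL(n,\Z)$ of Frobenius norm at most $T$ is $c_nT^{n^2-n}+O(T^{n^2-n-2})$, and this remainder is best possible. More generally, for the ball defined by a positive nonsingular integral form of degree $d$, the remainder has exact order $T^{n^2-n-d}$ once $n$ is large in terms of $d$. We also count the matrices on each sphere, and those at which the form is prime.
\end{abstract}
\maketitle

\section{Introduction and statement of result}

Let $\Gamma=\SL(n,\Z)$, and let $F$ be a form of degree $d\ge2$, with integer coefficients, in the $n^2$ entries of a matrix. We assume that $F$ is positive on nonzero real matrices. We also assume that it is nonsingular, that is, its gradient has no complex zero other than the origin. The main example is the square of the Frobenius norm, $F(x)=\sum x_{ij}^2$. Every positive definite integral quadratic form is allowed, and so is $\sum x_{ij}^d$ for even $d$. Put
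\[
\cN(T)=\#\{\gamma\in\Gamma: F(\gamma)\le T^d\}.
\]
The lattice point problem asks for the largest saving $\delta$ in the formula
\begin{equation}\label{problem}
\cN(T)=c_FT^{n^2-n}+O_\varepsilon(T^{n^2-n-\delta+\varepsilon}),
\end{equation}
where $c_F>0$ is a volume constant (Lemma \ref{volume}). Since $F(\gamma)$ is an integer, $\cN(T)$ is constant while $T^d$ moves between consecutive integers. Hence $\delta\le d$.

For the Frobenius norm and $n=2$ this is the hyperbolic circle problem, where Selberg obtained $\delta=2/3$ (see \cite[Chapter 12]{Iw}). For $n\ge3$, Duke, Rudnick and Sarnak \cite{DRS} obtained $\delta=1/(n+1)$, and Gorodnik, Nevo and Yehoshua \cite{GNY} roughly doubled this for large $n$. Blomer and Lutsko \cite{BL} used the spectral decomposition of $L^2(\Gamma\backslash\SL(n,\R))$ to reach a saving that tends to $1$ as $n\to\infty$. The analogue of Selberg's exponent for general $n$ is $2(n-1)/(n+1)$, which is still less than $2$. For general norms, the mixing method of Eskin and McMullen \cite{EM} gives the main term, and Gorodnik and Nevo \cite{GN} give a power saving. We show that $\delta=d$ holds, without the $\varepsilon$, when $n$ is large.

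We count the solutions of $F(\gamma)=N$ for each $N$ by the circle method. Bourgain and Kontorovich \cite{BK1,BK2} showed that an exponential sum over a matrix group becomes a bilinear form when one writes $\gamma=gh$. They sum over specially constructed product sets. To estimate a remainder we must instead count every matrix with weight exactly one, and the following identity does this. Let $\cP$ be the cone of positive definite symmetric $n\times n$ matrices, and write $x^t$ for the transpose and $x^{-t}$ for its inverse.

\begin{Lemma}[Cutting a matrix in two]\label{cut}
Let $\chi:\cP\to[0,\infty)$ satisfy $\sum_{h\in\Gamma}\chi(h^{-t}Zh^{-1})=1$ for all $Z\in\cP$. Then, for every $\gamma\in\Gamma$ and every $\lambda>0$,
\[
\sum_{\substack{g,h\in\Gamma\\ gh=\gamma}}\chi\big(g^tg+\lambda(hh^t)^{-1}\big)=1 .
\]
\end{Lemma}
\begin{proof}
Take $Z=\gamma^t\gamma+\lambda I$ and $g=\gamma h^{-1}$.
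\end{proof}

The argument of $\chi$ is a function of $g$ plus a function of $h$, so the variables are easy to separate. The free parameter $\lambda$ decides the sizes of the two factors.

Write $e(x)=e^{2\pi ix}$ and $\nu=(n^2-n)/d$. Fix a smooth function $w\ge0$, supported in $[1/2,2]$, with $w(1)=1$. For $T\ge2$ and $X=T^d$, define
\[
S(\theta)=\sum_{\gamma\in\Gamma}w\Big(\frac{F(\gamma)}{X}\Big)e(\theta F(\gamma)).
\]
The corresponding local factors are
\[
s(b/q)=\frac1{|\SL(n,\Z/q\Z)|}\sum_{x\in\SL(n,\Z/q\Z)}e\Big(\frac{bF(x)}q\Big),\qquad
J(y)=\nu\int_0^\infty w(u)u^{\nu-1}e(yu)\,du .
\]
We call
\[
Q(\theta)=\min_{q\ge1}\max(q,X\|q\theta\|)
\]
the height of $\theta$, where $\|\cdot\|$ is the distance to the nearest integer. Dirichlet's theorem gives $Q(\theta)\le X^{1/2}$.

\begin{Proposition}\label{prop}
Let $n\ge d^3\,2^{4d+17}$, and put $Q_0=T^{1/(10n)}$.
\begin{enumerate}
\item If $Q(\theta)\ge Q_0$, then $S(\theta)\ll X^{\nu-2}$.
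\item If $q\le Q_0$ and $X|\xi|\le Q_0$, then $S(b/q+\xi)=c_F\,s(b/q)J(X\xi)X^\nu+O(X^{\nu-2})$.
\end{enumerate}
\end{Proposition}

Integrating over $\theta$ gives our main result.

\begin{Theorem}\label{main}
Let $F$ be as above and $n\ge d^3\,2^{4d+17}$. Then
\begin{equation}\label{ball}
\cN(T)=c_FT^{n^2-n}+O(T^{n^2-n-d}),
\end{equation}
and the remainder is not $o(T^{n^2-n-d})$. Moreover, for every integer $N\ge1$,
\begin{equation}\label{sphere}
\#\{\gamma\in\Gamma:F(\gamma)=N\}=\nu c_F\,\mathfrak S(N)N^{\nu-1}+O(N^{\nu-2}),
\end{equation}
where the series
\[
\mathfrak S(N)=\sum_{q\ge1}\ \sum_{\substack{b\bmod q\\(b,q)=1}}s(b/q)\,e(-bN/q)
\]
converges absolutely.
\end{Theorem}

Friedlander and Iwaniec \cite{FI} studied prime values of $\sum\gamma_{ij}^2$ on $\SL(2,\Z)$ under a hypothesis on primes in progressions. The affine sieve \cite{BGS,NS} produces almost prime values of general polynomials. In large rank, \eqref{sphere} gives an unconditional asymptotic formula for prime values.

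\begin{Corollary}\label{primes}
Under the same assumptions, let $\varrho(p)$ be the proportion of $\SL(n,\Z/p\Z)$ on which $F$ vanishes. Then
\[
\sum_{\substack{\gamma\in\Gamma\\F(\gamma)\le T^d}}\Lambda(F(\gamma))=\Big(c_F\prod_p\frac{1-\varrho(p)}{1-1/p}+o(1)\Big)T^{n^2-n}.
\]
The product converges absolutely. It is positive for $F(x)=\sum x_{ij}^2$.
\end{Corollary}

\begin{Remark}
The lower bound on $n$ is very large and has not been optimized. We prove nothing for small $n$, or for forms with irrational coefficients.
\end{Remark}

Implied constants may depend on $n$, $F$, $w$ and $\varepsilon$. Proposition \ref{prop} is trivial for bounded $T$, so in its proof we take $T$ large.

\section{Proof sketch}

For this outline we ignore the cusp of $\Gamma\backslash\SL(n,\R)$. Lemma \ref{cut} turns $S(\theta)$ into bilinear forms
\[
\sum_{|g|\ll P}\ \sum_{|h|\ll P}\alpha(g)\beta(h)\,e(\theta F(gh)),\qquad P=T^{1/2},
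\]
with bounded coefficients supported on $\Gamma$. The Cauchy--Schwarz inequality removes the coefficients, and the two determinant conditions go with them. What remains is an ordinary Weyl sum in $4n^2$ variables. Birch's method saves $Q^{\kappa n^2}$, where $Q=Q(\theta)$ and $\kappa>0$ depends only on $d$.

Matrices of determinant one have density about $P^{-n}$, so dropping the determinant conditions costs $T^{n/2}$. The saving has exponent of order $n^2$ and the cost has exponent of order $n$. We therefore win as soon as $Q\ge T^{1/(\kappa n)}$.

The spectral gap for congruence subgroups evaluates $S(\theta)$ when $Q\le T^{1/(10n)}$. This leaves an intermediate range. There the phase hardly changes when $g$ and $h$ are moved by moderate multiples of the denominator of $\theta$. Averaging over these moves spreads the coefficients over many more integer matrices. An elementary count shows that the cost then falls to $Q^{O_d(n)}$, which is again smaller than the saving.

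\section{Preliminaries on \texorpdfstring{$\SL(n)$}{SL(n)}}

Let $G=\SL(n,\R)$, with Haar measure normalized by $\vol(\Gamma\backslash G)=1$. We write $|\cdot|$ for the Euclidean norm of a vector or a matrix.

\subsection{The volume}

\begin{Lemma}\label{volume}
There is a constant $c_F>0$ such that
\[
\vol\{g\in G:F(g)\le T^d\}=c_FT^{n^2-n}\big(1+O(T^{-n/3})\big).
\]
\end{Lemma}
\begin{proof}
Write $g=Tk\diag(s_1,\dots,s_n)k'$, with $k,k'\in\mathrm{SO}(n)$, $s_1\ge\dots\ge s_n>0$ and $s_1\cdots s_n=\tau:=T^{-n}$. Up to a constant, Haar measure is
\[
T^{n^2-n}\prod_{i<j<n}(s_i^2-s_j^2)\prod_{i<n}\Big(s_i-\frac{s_n^2}{s_i}\Big)\,ds_1\cdots ds_{n-1}\,dk\,dk'.
\]
Remove the factor $T^{n^2-n}$. Let $v(u)$ be the integral over $F(k\diag(s)k')\le u$ that results from replacing $s_n$ by $0$ throughout. By homogeneity $v(u)=c_Fu^\nu$, with $0<c_F<\infty$.

When $F(k\diag(s)k')\le2$, all the $s_i$ are bounded and the density is $O(s_1\cdots s_{n-1})$. So the region $s_1\cdots s_{n-1}\le\tau^{1/3}$ contributes $O(\tau^{1/3})$, both before and after the replacement. Elsewhere $s_n\le\tau^{2/3}$ and $s_{n-1}\gg\tau^{1/3}$, so the condition $s_n\le s_{n-1}$ is automatic. There the replacement changes the density and the value of $F$ by $O(\tau^{2/3})$. The original integral is therefore $v(1+O(\tau^{2/3}))+O(\tau^{1/3})$.
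\end{proof}

\subsection{Counting in residue classes}

The next lemma is a smooth version of the counting argument in \cite{DRS,GN}. Let $\Gamma(q)$ be the principal congruence subgroup of level $q$.

\begin{Lemma}\label{mixing}
Let $n\ge7$ and $K\ge1$. Let $\Phi$ be a smooth function on real $n\times n$ matrices, supported in a fixed ball, whose derivatives of order $j\ge0$ are $O_j(K^j)$. Then, uniformly in $q\ge1$ and $\gamma_0\in\Gamma$,
\[
\sum_{\gamma\in\Gamma(q)\gamma_0}\Phi(\gamma/T)=\frac1{[\Gamma:\Gamma(q)]}\int_G\Phi(g/T)\,dg+O\big(K^{n^2}T^{n^2-n+1-n/4}\big).
\]
\end{Lemma}
\begin{proof}
Let $\pi$ be the representation of $G$ on the functions of mean zero in $L^2(\Gamma(q)\backslash G)$. We use two known facts.
\begin{itemize}
\item A unitary representation of $G$ without invariant vectors has a dense subspace whose matrix coefficients lie in $L^p(G)$ for all $p>2(n-1)$; see \cite{Oh}.
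\item Convolution by $f$ on $L^2(G)$ has norm $O(\|f\|_{3/2})$. This is the Kunze--Stein inequality \cite{Co}.
\end{itemize}
Let $k\in\{n,n+1\}$ be even. By the first fact, $\pi^{\otimes k}$ embeds in a multiple of the regular representation.

We follow Nevo \cite{Ne}. Let $0\le f\le1$ be supported on a set of volume at most $V$, and let $u$ be a real unit vector. Jensen's inequality for the measure $(f^**f)(g)\,dg$ gives
\[
\|\pi(f)u\|^{2k}\le\|f\|_1^{2k-2}\,\|\pi^{\otimes k}(f)u^{\otimes k}\|^2\ll V^{2k-2/3}.
\]
Split $\Phi(\cdot/T)$ into four nonnegative parts, and take $V\asymp T^{n^2-n}$ by Lemma \ref{volume}. Since $(n^2-n)/(3k)\ge n/4$, we obtain
\begin{equation}\label{gap}
\|\pi(\Phi(\cdot/T))\|\ll T^{n^2-n-n/4}.
\end{equation}

Fix a real, smooth, compactly supported function $\psi_0$ on the Lie algebra of $G$, with integral $1$ and vanishing moments of orders $1,\dots,n^3-1$. Let $\rho=c/(KT^{1/n^2})$, with $c>0$ small. Let $\psi(h)\,dh$ be the image of $\psi_0(Y)\,dY$ under $Y\mapsto\exp(\rho Y)$. The support of $\psi$ injects into $\Gamma\backslash G$, and $\|\psi\|_2^2\ll K^{n^2}T$. By Taylor's theorem,
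\[
\Phi^\psi(x):=\iint\psi(h_1)\psi(h_2)\Phi(h_1^{-1}xh_2)\,dh_1\,dh_2=\Phi(x)+O\big((K\rho)^{n^3}\big)=\Phi(x)+O(T^{-n}).
\]
Both functions are supported in a fixed ball. By Lemma \ref{columns} below, replacing $\Phi$ by $\Phi^\psi$ in the sum costs $O(T^{n^2-2n})$.

Put $\Psi_1(x)=\sum_{\gamma\in\Gamma(q)}\psi(\gamma x)$ and $\Psi_2(x)=\sum_{\gamma\in\Gamma(q)}\psi(\gamma_0^{-1}\gamma x)$. Unfolding gives
\[
\sum_{\gamma\in\Gamma(q)\gamma_0}\Phi^\psi(\gamma/T)=\int_G\Phi(g/T)\int_{\Gamma(q)\backslash G}\Psi_1(x)\Psi_2(xg)\,dx\,dg .
\]
Each $\Psi_i$ has integral $1$ and norm $\|\psi\|_2$. Their constant components give the main term, and \eqref{gap} bounds the rest.
\end{proof}

\subsection{An upper bound in boxes}

\begin{Lemma}\label{columns}
Let $1\le Y_1\le\dots\le Y_n$ and $R_1,\dots,R_n\ge1$. Let $q\ge1$ be an integer and $c_1,\dots,c_n\in\Z^n$. The number of integer matrices of determinant $\pm1$ whose columns satisfy
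\[
|x_k|\le Y_k,\qquad x_k\in c_k+q\big(\Z^n\cap[-R_k,R_k]^n\big)
\]
is
\[
\ll_n Y_n^{n-1}\prod_{k=1}^{n-1}\big(R_k^{n-1}+Y_k^{k-1}\log 2Y_k\big).
\]
In particular, the number with $|x_k|\le Y_k$ for all $k$ is $O_n((Y_1\cdots Y_n)^{n-1})$.
\end{Lemma}
\begin{proof}
A lattice with successive minima $\mu_i$ has covolume $\asymp\prod\mu_i$, and it has $O(\prod\max(1,t/\mu_i))$ points in any ball of radius $t$.

Let $V_k$ be the real span of $x_1,\dots,x_k$. These vectors are part of a basis of $\Z^n$, so they form a basis of $V_k\cap\Z^n$. This lattice has covolume $\Delta_k=\prod_{i\le k}\dist(x_i,V_{i-1})$, and its minima are at most $Y_k$. Given the first $n-1$ columns, the last lies in one of two cosets of $V_{n-1}\cap\Z^n$. It therefore has $O(Y_n^{n-1}/\Delta_{n-1})$ possible values. Summing over $x_{n-1},\dots,x_1$ in turn, we see that it suffices to prove
\begin{equation}\label{onestep}
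\sum_{x_k\notin V_{k-1}}\frac1{\dist(x_k,V_{k-1})}\ll R_k^{n-1}+Y_k^{k-1}\log 2Y_k\qquad(1\le k\le n-1).
\end{equation}
Here the earlier columns are fixed, and $x_k$ satisfies the conditions of the lemma.

For $t\ge1$, a volume comparison shows that $O(R_k^{k-1}\min(t,R_k)^{n-k+1})$ of these $x_k$ lie within distance $t$ of $V_{k-1}$. Since $n-k+1\ge2$, dyadic summation shows that the distances at least $1$ contribute $O(R_k^{n-1})$.

Now let $t\le1$, and let $L$ be the projection of $\Z^n$ to $V_{k-1}^\perp$. Its covolume is $1/\Delta_{k-1}$, and its minima $\mu_i$ are at most $1$. If $t<\mu_1$, it has no nonzero vector of length at most $t$. Otherwise the number of such vectors is
\[
\ll\frac t{\mu_1}\prod_{i\ge2}\frac1{\mu_i}\ll t\Delta_{k-1}.
\]
Each has $O(Y_k^{k-1}/\Delta_{k-1})$ lifts of length at most $Y_k$. So $O(tY_k^{k-1})$ of the $x_k$ have distance in $(0,t]$ from $V_{k-1}$. Every nonzero distance is at least $1/\Delta_{k-1}\ge Y_k^{-n}$. Another dyadic summation proves \eqref{onestep}.

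For the last assertion take $q=1$, $c_k=0$ and $R_k=Y_k$.
\end{proof}

The columns may of course be reordered, or replaced by rows.

\section{Weyl differencing}

For a form $\Theta$, let $\Sing\Theta$ be the set of complex zeros of its gradient. We use the following result of Birch \cite[Sections 2--4]{Bi}.

\begin{Lemma}\label{birch}
Let $\Theta\in\Z[z_1,\dots,z_m]$ be a form of degree $k\ge2$ such that $\Sing\Theta$ has codimension at least $\sigma$ in $\C^m$. There is a constant $C=C(\Theta)\ge1$ with the following property. Let $\theta\in\R$, let $1\le R\le P$, and let $p$ be a real polynomial of degree less than $k$. Then either
\[
\sum_{z\in\Z^m\cap[1,P]^m}e(\theta\Theta(z)+p(z))\ll_{\Theta,\varepsilon}P^{m+\varepsilon}R^{-\sigma/2^{k-1}},
\]
or there is an integer $1\le q\le CR^{k-1}$ with $\|q\theta\|\le CR^{k-1}P^{-k}$.
\end{Lemma}

The estimate is uniform in $p$. Indeed, its proof begins by differencing $k-1$ times and bounding the resulting linear sums in absolute value, which removes $p$.

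From now on we put
\[
P=T^{1/2},\qquad \kappa=\frac1{(2d-1)2^{2d+3}}.
\]
The hypothesis on $n$ in Proposition \ref{prop} implies the first of the inequalities
\begin{equation}\label{numerics}
n\ge500\,d/\kappa^2,\qquad 1/\kappa\ge36d+2,
\end{equation}
and the second holds for all $d\ge2$.

\begin{Lemma}\label{bilinear}
Let $\alpha$ and $\beta$ be functions on integer $n\times n$ matrices, each supported in an integer translate of $[1,P]^{n^2}$. Then, uniformly in the translates,
\[
\sum_{x,y}\alpha(x)\beta(y)e(\theta F(xy))\ll\|\alpha\|_2\|\beta\|_2\,P^{n^2+\varepsilon}Q(\theta)^{-\kappa n^2}.
\]
\end{Lemma}
\begin{proof}
Let $M$ be the matrix $(e(\theta F(xy)))_{x,y}$ on the two cubes. Its operator norm satisfies
\[
\|M\|^4\le\operatorname{tr}\big((MM^*)^2\big)=\sum_{x,x',y,y'}e(\theta\Theta(x,x',y,y')),
\]
where
\[
\Theta=F(xy)-F(x'y)-F(xy')+F(x'y').
\]
This is a form of degree $2d$ in $4n^2$ variables. We claim that $\Sing\Theta$ has codimension at least $n^2/4$.

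First consider $f(x,y)=F(xy)$. Fix $y$ of rank $n-r$. If $(x,y)\in\Sing f$, then $\nabla F(xy)\,y^t=0$, so $\nabla F(xy)$ lies in a linear space of dimension $nr$. The map $\nabla F$ is finite, because its components are forms of equal positive degree whose only common zero is the origin. So $xy$ lies in a set of dimension at most $nr$. The fibres of $x\mapsto xy$ have dimension $nr$, so $x$ lies in a set of dimension at most $2nr$. Matrices of rank $n-r$ have codimension $r^2$. Hence this part of $\Sing f$ has codimension at least
\[
r^2+\max(0,n^2-2nr)=\max\big(r^2,(n-r)^2\big)\ge n^2/4.
\]
The intersection of $\Sing\Theta$ with $x'=y'=0$ is contained in $\Sing f$. Every component of $\Sing\Theta$ passes through the origin, so $\dim\Sing\Theta\le\dim\Sing f+2n^2$. This proves the claim.

Translating the cubes adds only terms of lower degree. Apply Lemma \ref{birch} with $k=2d$ and $R=(Q(\theta)/2C)^{1/(2d-1)}$. If $R<1$, the assertion is trivial. We have $R\le P$ because $Q(\theta)\le P^d$. Since $P^{2d}=X$, the second alternative of Lemma \ref{birch} contradicts the definition of $Q(\theta)$. The first gives $\|M\|^4\ll P^{4n^2+\varepsilon}Q(\theta)^{-4\kappa n^2}$.
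\end{proof}

\section{The set up}

We construct the function $\chi$ of Lemma \ref{cut} and use it to bound $S(\theta)$ by bilinear forms. Some care is needed because $\Gamma\backslash G$ is not compact.

\subsection{A partition of unity}

Choose a measurable fundamental domain $\cF$ for $\Gamma\backslash G$ inside a Siegel set. Its elements have the form $u\diag(t_1,\dots,t_n)k$, where $u$ is a bounded upper unipotent matrix, $t_i\gg t_{i+1}>0$ and $k\in\mathrm{SO}(n)$. In these coordinates Haar measure is proportional to $\prod_{i<j}(t_j/t_i)\,du\,d^\times t\,dk$.

For $D=\diag(D_1,\dots,D_n)$ with $D_i\in2^\Z$, let $\cF_D$ be the part of $\cF$ where $D_i\le t_i<2D_i$ for all $i$. We consider only those $D$ for which $\cF_D$ is nonempty. Then $\det D\asymp1$, and $D^{-1}\cF_D$ lies in a fixed compact subset of $\mathrm{GL}(n,\R)$. Also
\[
\vol\cF_D\ll\omega(D):=\prod_{i<j}\min(D_i/D_j,D_j/D_i).
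\]
Put $H(D)=\prod_i\max(D_i,D_i^{-1})$. If $\ell_i=\log D_i$, then $\sum_j|\ell_i-\ell_j|\ge n|\ell_i|-O(1)$. Summing over $i$ gives
\begin{equation}\label{Hbound}
H(D)^n\ll\omega(D)^{-2}.
\end{equation}

Fix a smooth function $\phi\ge0$ on $\cP$ that is invariant under scaling, has compact support modulo scaling, and satisfies $\int_G\phi(zz^t)\,dz=1$. Define
\[
\chi_D(Z)=\int_{\cF_D}\phi(z^{-1}Zz^{-t})\,dz .
\]
The sets $h^t\cF_D$ partition $G$, so
\[
\sum_D\sum_{h\in\Gamma}\chi_D(h^{-t}Zh^{-1})=\int_G\phi(z^{-1}Zz^{-t})\,dz=1 .
\]
Thus Lemma \ref{cut} applies to $\chi=\sum_D\chi_D$. Since $D^{-1}\cF_D$ lies in a fixed compact set, the function $Z\mapsto\chi_D(DZD)$ is supported in a fixed compact set modulo scaling. On compact subsets of $\cP$, its derivatives of any fixed order are $O(\omega(D))$.

\subsection{Choosing the cut}

Fix a smooth nondecreasing function $\Omega$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\gamma\in\Gamma$ put $Z_\lambda=\gamma^t\gamma+\lambda I$. As $\lambda$ runs from $0$ to $\infty$, $\det Z_\lambda$ increases from $1$ to $\infty$. Therefore
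\begin{equation}\label{telescope}
\sum_{\lambda\in2^\Z}\Big(\Omega(T^{-n}\det Z_{2\lambda})-\Omega(T^{-n}\det Z_\lambda)\Big)=1 .
\end{equation}
A nonzero term has $\det Z_{2\lambda}>T^n$ and $\det Z_\lambda<2T^n$. Hence $\det Z_\lambda\asymp T^n$ and $\lambda\ll T$. The matrices in $S(\theta)$ satisfy $|\gamma|\ll T$, so the least eigenvalue of $\gamma^t\gamma$ is $\gg T^{2-2n}$. This forces $\lambda\gg T^{2-2n}$. So only $O(\log T)$ values of $\lambda$ occur in all.

Insert \eqref{telescope} into $S(\theta)$, and apply Lemma \ref{cut} for each $\lambda$. For given $\lambda$ and $D$, put
\[
\tilde g=P^{-1}gD^{-1},\qquad\tilde h=P^{-1}Dh,\qquad A=\tilde g^t\tilde g,\qquad B=\lambda T^{-1}D^{-1}(hh^t)^{-1}D^{-1}.
\]
For $\gamma=gh$ we have $\gamma=T\tilde g\tilde h$ and $Z_\lambda=T^2\,\tilde h^t(A+B)\tilde h$. It follows that
\[
S(\theta)=\sum_{\lambda,D}\ \sum_{g,h\in\Gamma}w(F(\tilde g\tilde h))\,W_D(A,B)\,e(\theta F(gh)),
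\]
where
\[
W_D(A,B)=\chi_D\big(D(A+B)D\big)\Big(\Omega\big(\det D^2\cdot\det(A+2B)\big)-\Omega\big(\det D^2\cdot\det(A+B)\big)\Big).
\]

\subsection{Separating the variables}

In a nonzero term, $\det(A+B)\asymp1$, and the support of $\chi_D$ then confines $A+B$ to a fixed compact subset of $\cP$. Since $A$ and $B$ are positive definite, $\tilde g$ and $B$ are bounded. Since $|Z_\lambda|\ll T^2$, the matrix $\tilde h$ is bounded too. So, for a suitable constant $C_0$, the variables lie in
\[
\cG_D=\{g\in\Gamma:|\tilde g|\le C_0\},\qquad\cH_D=\{h\in\Gamma:|\tilde h|\le C_0\}.
\]
The $i$-th column of $g\in\cG_D$ has length at most $C_0PD_i$, and the $i$-th row of $h\in\cH_D$ has length at most $C_0P/D_i$. Both sets are nonempty for only $O((\log T)^n)$ choices of $D$. Lemma \ref{columns} gives
\begin{equation}\label{sizes}
|\cG_D|,\ |\cH_D|\ll P^{n^2-n}.
\end{equation}

Multiply the weight $w(F(\tilde g\tilde h))W_D(A,B)$ by fixed smooth cutoffs that equal $1$ on the compact sets just found. It becomes a smooth function of $(\tilde g,\tilde h,B)$ with fixed compact support and derivatives $O(\omega(D))$. Its Fourier transform therefore has $L^1$ norm $O(\omega(D))$. As $\tilde h$ and $B$ depend only on $h$, Fourier inversion separates $g$ from $h$. We have proved the following.

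\begin{Lemma}\label{reduction}
We have $S(\theta)\ll(\log T)^{n+1}\max_D\omega(D)\Sigma_D$, where
\[
\Sigma_D=\sup_{|\alpha|,|\beta|\le1}\Big|\sum_{g\in\cG_D}\sum_{h\in\cH_D}\alpha(g)\beta(h)\,e(\theta F(gh))\Big|.
\]
\end{Lemma}

\section{\texorpdfstring{Analysis of $S(\theta)$}{Analysis of S}}

We first prove part (1) of Proposition \ref{prop}. Let $Q=Q(\theta)\ge Q_0$. By Lemma \ref{reduction}, it suffices to show that
\begin{equation}\label{goal}
\omega(D)\Sigma_D\ll T^{n^2-n-3d+\varepsilon}.
\end{equation}
If $\omega(D)\le T^{-3d}$, this follows from \eqref{sizes}. We may therefore assume $T^{-3d}<\omega(D)\le1$. Writing $H=H(D)$, we get from \eqref{Hbound} that
\begin{equation}\label{Hsmall}
H^n\ll T^{6d}.
\end{equation}

Suppose that $\alpha$ and $\beta$ are supported on integer matrices with $|xD^{-1}|\ll P$ and $|Dy|\ll P$, respectively. The two supports are covered by $m_1$ and $m_2$ disjoint cubes of the kind in Lemma \ref{bilinear}, where
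\[
m_1\ll\prod_i\max(1,D_i)^n,\qquad m_2\ll\prod_i\max(1,D_i^{-1})^n.
\]
We have $(m_1m_2)^{1/2}\ll H^{n/2}\ll T^{3d}$. That lemma and the Cauchy--Schwarz inequality give
\begin{equation}\label{boxes}
\sum_{x,y}\alpha(x)\beta(y)e(\theta F(xy))\ll\|\alpha\|_2\|\beta\|_2\,P^{n^2}T^{3d+\varepsilon}Q^{-\kappa n^2}.
\end{equation}

\subsection{Large height}

Suppose that $Q\ge T^{1/(\kappa n)}$. Then $Q^{\kappa n^2}\ge T^n$, and \eqref{sizes} and \eqref{boxes} give
\[
\Sigma_D\ll P^{2n^2-n}\,T^{3d-n+\varepsilon}=T^{n^2-n}\,T^{3d-n/2+\varepsilon}.
\]
This proves \eqref{goal}, since $n\ge12d$.

\subsection{Intermediate height}

Now suppose that $T^{1/(10n)}\le Q\le T^{1/(\kappa n)}$. By the definition of the height,
\[
\theta=b/q+\xi,\qquad q\le Q,\qquad qX|\xi|\le Q .
\]
Put $R=P/(QH)$. By \eqref{numerics} and \eqref{Hsmall} we have $R\ge T^{1/3}$. Let $U$ be the set of integer matrices with entries in $[-R,R]$.

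For $g\in\cG_D$, $h\in\cH_D$ and $u,v\in U$, put $x=g+qu$ and $y=h+qv$. Then $F(xy)\equiv F(gh)\pmod q$, so
\begin{equation}\label{shift}
e(\theta F(gh))=e(\theta F(xy))\,e(-\Xi),\qquad\Xi=\xi\big(F(xy)-F(gh)\big).
\end{equation}
In terms of the bounded matrices $\tilde u=u/R$ and $\tilde v=v/R$,
\[
x=P(\tilde g+\tilde uE)D,\qquad y=PD^{-1}(\tilde h+E'\tilde v),
\]
where $E=(qR/P)D^{-1}$ and $E'=(qR/P)D$. The entries of $E$ and $E'$ are at most $q/Q\le1$. Hence $x$ and $y$ lie in the regions allowed in \eqref{boxes}. Moreover,
\[
\Xi=X\xi\Big(F\big((\tilde g+\tilde uE)(\tilde h+E'\tilde v)\big)-F(\tilde g\tilde h)\Big)
\]
is a polynomial in $\tilde g,\tilde u,\tilde h,\tilde v$ whose coefficients are $O(X|\xi|q/Q)=O(1)$.

Multiply $e(-\Xi)$ by a fixed smooth cutoff and apply Fourier inversion. This separates $(g,u)$ from $(h,v)$ at a bounded cost. Averaging \eqref{shift} over $u,v\in U$, we find that $\Sigma_D$ is bounded by a constant times the supremum of the sums in \eqref{boxes} with
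\[
|\alpha(x)|\le\frac{m(x)}{|U|},\qquad m(x)=\#\big(\cG_D\cap(x+qU)\big),
\]
and with the corresponding bound on $\beta$. Since $\sum_xm(x)=|\cG_D||U|$, we have
\begin{equation}\label{l2}
\|\alpha\|_2^2\le|\cG_D|\,\max_x\frac{m(x)}{|U|}.
\end{equation}

We bound $m(x)$ by Lemma \ref{columns}. Put $L=QH^2$. All the column bounds for $\cG_D$ are $O(PH)=O(RL)$. The $k$-th factor in that lemma is therefore $O(R^{n-1}\max(1,L^nR^{k-n})\log T)$, and
\[
m(x)\ll(\log T)^nR^{n^2-n}L^n\prod_{k=1}^{n-1}\max\big(1,L^nR^{k-n}\big).
\]
Now $L^n\ll T^{1/\kappa+12d}$ and $R\ge T^{1/3}$. So the factors with $n-k\ge3/\kappa+36d$ are $O(1)$, and each remaining factor is at most $L^n$. Also $|U|\asymp R^{n^2}$ and $R^{-n}\le P^{-n}L^n$. Using \eqref{numerics}, we obtain
\[
\frac{m(x)}{|U|}\ll T^\varepsilon P^{-n}(L^n)^{3/\kappa+36d+2}\le T^\varepsilon P^{-n}L^{4n/\kappa}.
\]
Since $T\le Q^{10n}$, the bound \eqref{Hsmall} gives $L^n\ll Q^nT^{12d}\le Q^{121dn}$. Thus \eqref{sizes} and \eqref{l2} yield
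\[
\|\alpha\|_2^2\ll T^\varepsilon P^{n^2-2n}Q^{484dn/\kappa}.
\]
The same argument with rows in place of columns bounds $\|\beta\|_2^2$. Substituting in \eqref{boxes}, we get
\[
\Sigma_D\ll T^{n^2-n+3d+\varepsilon}\,Q^{-n(\kappa n-484d/\kappa)}.
\]
By \eqref{numerics} we have $\kappa n-484d/\kappa\ge16d/\kappa\ge60d$, and $Q^{60dn}\ge T^{6d}$. This proves \eqref{goal}, and hence part (1) of Proposition \ref{prop}.

\subsection{Small height}

Let $q\le Q_0$ and $X|\xi|\le Q_0$. Split $S(b/q+\xi)$ into residue classes modulo $q$. The reduction map $\Gamma\to\SL(n,\Z/q\Z)$ is onto, and there are at most $Q_0^{n^2}$ classes. Apply Lemma \ref{mixing} to each class, with
\[
\Phi(x)=w(F(x))\,e(X\xi F(x)),\qquad K=Q_0.
\]
Since $Q_0^{2n^2}=T^{n/5}$, this gives
\[
S(b/q+\xi)=s(b/q)\int_G\Phi(g/T)\,dg+O\big(X^\nu T^{1-n/20}\big).
\]
By Lemma \ref{volume} and integration by parts, the integral equals
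\[
c_FJ(X\xi)X^\nu+O(Q_0X^\nu T^{-n/3}).
\]
Both errors are $O(X^{\nu-2})$, because $n\ge20(2d+1)$. This completes the proof of Proposition \ref{prop}. \qed

\section{The singular series and summation over spheres}

\subsection{The singular series}

Let $q\ge2$ and $(b,q)=1$. Take $T=q^{10n}$, so that $Q_0=q$. Since $X\ge q^2$, we have $Q(b/q)=q$. Both parts of Proposition \ref{prop} then apply at $\theta=b/q$. As $J(0)>0$, comparing them gives
\begin{equation}\label{local}
s(b/q)\ll X^{-2}=q^{-20dn}.
\end{equation}
In particular, $\mathfrak S(N)$ converges absolutely.

\subsection{Proof of Theorem \ref{main}}

Let $N$ be large and take $X=N$. The number of $\gamma\in\Gamma$ with $F(\gamma)=N$ is
\[
r(N)=\int_0^1S(\theta)e(-N\theta)\,d\theta .
\]
The arcs $|\theta-b/q|\le Q_0/X$, with $q\le Q_0$ and $(b,q)=1$, are disjoint modulo $1$. Outside them $Q(\theta)\ge Q_0$. Proposition \ref{prop} therefore gives
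\[
r(N)=c_FN^{\nu-1}\sum_{q\le Q_0}\ \sum_{\substack{b\bmod q\\(b,q)=1}}s(b/q)e(-bN/q)\int_{-Q_0}^{Q_0}J(y)e(-y)\,dy+O(N^{\nu-2}).
\]
The function $J$ decays rapidly, so by Fourier inversion the integral is $\nu+O(N^{-1})$. By \eqref{local}, completing the sum over $q$ changes it by $O(Q_0^{2-20dn})=O(N^{-1})$. This proves \eqref{sphere}.

Now sum \eqref{sphere} over $N\le X=T^d$. The error terms contribute $O(X^{\nu-1})$, and the term $q=1$ contributes $c_FX^\nu+O(X^{\nu-1})$. For $q\ge2$ and $(b,q)=1$, partial summation gives
\[
\sum_{N\le X}N^{\nu-1}e(-bN/q)\ll qX^{\nu-1}.
\]
By \eqref{local}, all these terms together contribute $O(X^{\nu-1})$. This proves \eqref{ball}.

Finally, $\cN(T)$ is constant for $N\le T^d<N+1$, while $c_FT^{n^2-n}$ increases by at least $\nu c_FN^{\nu-1}$ across this interval. Hence
\[
\limsup_{T\to\infty}\frac{|\cN(T)-c_FT^{n^2-n}|}{T^{n^2-n-d}}\ge\frac{\nu c_F}2 ,
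\]
which completes the proof. \qed

\subsection{Proof of Corollary \ref{primes}}

For fixed coprime $b$ and $q$, the prime number theorem in progressions gives
\[
X^{-\nu}\sum_{N\le X}\Lambda(N)\,\nu N^{\nu-1}e(-bN/q)\longrightarrow\frac{\mu(q)}{\varphi(q)} .
\]
The left side is bounded uniformly in $b$, $q$ and $X$. By \eqref{sphere}, \eqref{local} and dominated convergence,
\[
X^{-\nu}\sum_{N\le X}\Lambda(N)r(N)\longrightarrow c_F\sum_{q\ge1}\frac{\mu(q)}{\varphi(q)}\sum_{\substack{b\bmod q\\(b,q)=1}}s(b/q).
\]
The inner sum is multiplicative in $q$, and it equals $p\varrho(p)-1$ at a prime $p$. This gives the stated Euler product, which converges absolutely by \eqref{local}. The form $\sum x_{ij}^2$ takes the values $n$ and $n+1$ on $\Gamma$, so in that case $\varrho(p)<1$ for every $p$. \qed

\end{document}
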